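\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{mainthm}{Main Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{lel}{Local Equilibrium Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bZ}{\mathbf{Z}}
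\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\step}[1]{\medskip\noindent{\sc Step} #1.}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Quasi-linear SPDEs in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $\partial_tu-a(u)\Delta u=\xi$ with space-time white noise in two space dimensions, the borderline case which sub-critical theories do not reach. For logarithmically attenuated noise and every value of the coupling constant, the renormalized solutions converge to the solution of a deterministic equation with a new coefficient $\bar a$, and their fluctuations are Gaussian. The function $1/\bar a$ is obtained from $1/a$ by running the porous medium equation. For the equation in divergence form we treat noise of full strength and prove triviality: every limit solves a linear heat equation, with a diffusivity selected by the logarithmic diffusion equation. The proofs use neither an expansion nor an invariant measure.
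\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the quasi-linear parabolic equation
\begin{equation}\label{eq:intro}
\partial_tu-a(u)\Delta u=\xi\qquad\text{on }\Dom:=(0,T)\times\T^2,
\end{equation}
where $\T^2=\R^2/\mathbb Z^2$, the coefficient $a$ is smooth and uniformly elliptic, and $\xi$ is space-time white noise. For a forcing of parabolic regularity $\alpha-2$, the equation is sub-critical in the sense of \cite{Hai14} when $\alpha>0$. The solution then varies by $r^\alpha$ on the length scale $r$, so freezing the coefficient becomes more accurate as $r$ decreases. Planar white noise corresponds to $\alpha=0$. Every dyadic scale now contributes equally to the variance of $u$, and no finite expansion around a frozen coefficient describes the solution. One has to find out how the whole function $a$ changes from one scale to the next.

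\medskip

The sub-critical theory of \eqref{eq:intro} began with \cite{OW19,GH19}. Otto, Sauer, Smith and Weber \cite{OSSW} proved a priori bounds for every $\alpha>0$, and noted that two-dimensional white noise just escapes their range. The model they assume was constructed and characterized in \cite{LOTT,Tem}. Local solution theories for sub-critical quasi-linear equations are developed in \cite{BHK,BGN,BD}.

At criticality, the results known to us concern equations with a linear leading part. Many of them are set in the weak coupling regime, where the noise is mollified on the scale $\eps$ and the coupling is of order $|\log\eps|^{-1/2}$. Examples are the KPZ equation \cite{CSZ}, its anisotropic version \cite{CET}, and the four-dimensional Anderson model \cite{GR,DS}. For Burgers-type equations with an explicit Gaussian invariant measure, the attenuation has been removed in \cite{CMT,CKM}. Closest to this article is the work on the planar semi-linear equation $\partial_tv-\Delta v=\sigma(v)\xi$. Dunlap and Gu \cite{DGu} discovered that its one-point law is governed by a forward-backward SDE in the scale variable. Dunlap and Graham \cite{DG1} developed the corresponding renormalization flow for $\sigma^2$, and Gaussian fluctuations were proved in \cite{Tao,DG2}. These works rest on the mild formulation, and the diffusivity in them does not flow. For non-linear diffusions at their critical dimension, one-loop computations with infinitely many couplings appear in the physics literature \cite{AV,AK}. We are not aware of an earlier limit theorem for such an equation.

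\medskip

We now state our results. Fix an even, non-negative $\eta\in C_c^\infty(B_1)$ with integral one. Let $\eta_\eps=\eps^{-2}\eta(\cdot/\eps)$, and let $\xi_\eps=\eta_\eps*\xi$ be the mollification in space. We write $dW=\xi\,dt$ and $dW_\eps=\xi_\eps\,dt$. Let $\FF$ be the class of smooth functions on $\R$ whose derivatives of order at least one are bounded. Throughout, $a\in\FF$ satisfies $\Lambda\le a\le\Lambda^{-1}$ for some $\Lambda\in(0,1)$, and $u_0\in C^\infty(\T^2)$. Given a coupling constant $\beta>0$, set
\begin{equation}\label{eq:delta}
\delta^2:=\frac{8\pi\beta}{\log(1/\eps)},\qquad h_\eps:=-\frac{\delta^2}2\|\eta_\eps\|_{L^2}^2\,\frac{a'}a,
\end{equation}
and let $u_\eps$ solve the renormalized equation
\begin{equation}\label{eq:ren}
\partial_tu_\eps-a(u_\eps)\Delta u_\eps+h_\eps(u_\eps)=\delta\xi_\eps,\qquad u_\eps(0)=u_0.
\end{equation}
For fixed $\eps$ this is a classical problem, as one sees by subtracting $\delta W_\eps$. The counter-term has the local form proposed in \cite{OSSW}, with a single term present.

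The limit is described by the porous medium equation, with $u$ in the role of the space variable. For $G\in\FF$, let $c_\tau$ and $G_\tau$, $\tau\ge0$, solve
\begin{equation}\label{eq:pme}
\partial_\tau c_\tau=\tfrac12(c_\tau^2)'',\quad c_0=\frac1a,\qquad\qquad\partial_\tau G_\tau=c_\tau G_\tau'',\quad G_0=G.
\end{equation}
In particular, $b(u):=\int_0^u1/a$ gives rise to increasing functions $b_\tau$ with $b_\tau'=c_\tau$. Put $\bar a:=1/c_\beta$, and define the function $\bar u$ and the Gaussian distribution $U$ by
\begin{align}
\partial_t\bar u-\bar a(\bar u)\Delta\bar u&=0,& b_\beta(\bar u(0))&=b(u_0),\label{eq:ubar}\\
\partial_tU-\bar a(\bar u)\Delta U-\bar a'(\bar u)(\Delta\bar u)U&=\xi,& U(0)&=0.\label{eq:U}
\end{align}

\begin{mainthm}\label{thm1}
For every $\beta>0$, every $G\in\FF$ and every $\varphi\in C^\infty(\overline\Dom)$,
\[
\frac1\delta\int_\Dom\varphi\,\big(G(u_\eps)-G_\beta(\bar u)\big)\longrightarrow\int_\Dom\varphi\,G_\beta'(\bar u)\,U\qquad\text{in law as }\eps\to0.
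\]
The convergence holds jointly for any finite collection of pairs $(G,\varphi)$.
\end{mainthm}

The choice $G(u)=u$ shows that $u_\eps\to\bar u$ and $\delta^{-1}(u_\eps-\bar u)\to U$ as distributions. Thus the noise disappears from the limiting equation, but it changes the coefficient and shifts the initial value. The convergence is only weak. Indeed, $G_\beta(u)=\E G(\mathcal Y_\beta)$ for the diffusion $d\mathcal Y_s=\sqrt{2c_{\beta-s}(\mathcal Y_s)}\,dB_s$ started at $u$, so the theorem also identifies the Young measure generated by $u_\eps$. There is no restriction on $\beta$ or on the size of $u_0$. In contrast, the linear multiplicative heat equation has a phase transition at a finite coupling, cf.~\cite{CSZ}.

\medskip

For the equation in divergence form,
\begin{equation}\label{eq:div}
\partial_tu_\eps-\nabla\cdot(a(u_\eps)\nabla u_\eps)=\xi_\eps,\qquad u_\eps(0)=u_0,
\end{equation}
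we can dispense with the attenuation. Let $A_\tau$ solve the logarithmic diffusion equation, and evaluate it at a late time:
\begin{equation}\label{eq:logdiff}
\partial_\tau A_\tau=(\log A_\tau)'',\quad A_0=a,\qquad\qquad\bar a_\eps:=A_{\frac1{8\pi}\log\frac1\eps}(0)\in[\Lambda,\Lambda^{-1}].
\end{equation}

\begin{mainthm}\label{thm2}
Let $u_\eps$ solve \eqref{eq:div}. Let $U_\eps$ solve $\partial_tU_\eps-\bar a_\eps\Delta U_\eps=\xi$, $U_\eps(0)=u_0$, with the same noise. Then for every $\varphi\in C^\infty(\overline\Dom)$,
\[
\lim_{\eps\to0}\E\Big|\int_\Dom\varphi\,(u_\eps-U_\eps)\Big|^2=0.
\]
The convergence is uniform over all $a\in\FF$ with $\Lambda\le a\le\Lambda^{-1}$.
\end{mainthm}

No small parameter enters this statement. By the uniformity, every limit point solves a linear stochastic heat equation even if $a$ is tuned with $\eps$ within the given ellipticity bounds. In this sense the continuum limit of \eqref{eq:div} is trivial in two dimensions.

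Both theorems concern space-time averages, and both use that $\xi_\eps$ is white in time. We do not treat \eqref{eq:ren} with noise of full strength.

\subsection{A Formal Derivation of the Flow}\label{sec:formal}
Both equations are instances of the It\^o equation
\begin{equation}\label{eq:v}
dv=\Delta\phi(v)\,dt+\delta\sigma(v)\,dW_\eps,\qquad v(0)=v_0\in C^\infty(\T^2),
\end{equation}
with $\phi,\sigma\in\FF$ and $\Lambda\le\phi',\sigma\le\Lambda^{-1}$. For \eqref{eq:ren}, take $v=b(u_\eps)$. The It\^o correction $\frac{\delta^2}2\|\eta_\eps\|_{L^2}^2b''$ equals $b'h_\eps$, so $v$ solves \eqref{eq:v} with $\phi=b^{-1}$ and $\sigma=1/\phi'$. For \eqref{eq:div}, take $v=\delta u_\eps$ and $\sigma=1$. In general, a solution of \eqref{eq:v} is an adapted weak solution with paths in $C([0,T];L^2)\cap L^2(0,T;H^1)$.

Let $P_\rho=e^{\rho\Delta}$ and $X=P_\rho v$. Suppose that $v$ is in local equilibrium, meaning that the average of any observable is a function of the average of $v$:
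\begin{equation}\label{eq:formal1}
P_\rho F(v)\approx F_{\tau}(X),\qquad\tau=\frac{\delta^2}{16\pi}\log\frac\rho{\eps^2}.
\end{equation}
Write $\Phi_\tau$ and $S_\tau$ for the functions belonging to $F=\phi$ and $F=\sigma^2$, and let $\dot\tau=d\tau/d\rho$. Applying $\partial_\rho-\Delta$ to \eqref{eq:formal1} gives $\dot\tau\,\partial_\tau F_\tau\approx F_\tau''|\nabla X|^2$. It\^o's formula for $X^2$ shows that, up to terms which average out over larger regions,
\begin{equation}\label{eq:formal2}
\nabla X\cdot\nabla P_\rho\phi(v)\approx\dot\tau\,P_\rho\sigma^2(v).
\end{equation}
Hence $\Phi_\tau'|\nabla X|^2\approx\dot\tau S_\tau$, and $\bF_\tau=(\Phi_\tau,S_\tau,F_\tau)$ should solve
\begin{equation}\label{eq:flow}
\partial_\tau\bF_\tau=\frac{S_\tau}{\Phi_\tau'}\,\bF_\tau'',\qquad\bF_0=(\phi,\sigma^2,F).
\end{equation}
The macroscopic scale $\rho=1$ corresponds to $\tau=\beta$. For linear $\phi$, the equation for $S$ is the flow of \cite{DGu,DG1}. Those papers allow unbounded and degenerate $\sigma$, which we do not.

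\medskip

The proof turns this computation into two implications. First, if \eqref{eq:formal1} holds with error $\theta$ on one scale, then De Giorgi--Nash theory shows that $X$ oscillates by little more than $\theta$ on each of the next $\theta^2/\delta^2$ dyadic scales. Second, if $X$ oscillates by about $\theta$ on all scales up to $\rho$, then \eqref{eq:formal2} forces the error in \eqref{eq:formal1} to be about $\theta^{3/2}$. The second implication is a quantitative PDE version of the uniqueness argument for forward-backward SDEs with a smooth decoupling field \cite{MPY}. Alternating the two, we reach the macroscopic scale with an error much smaller than $\delta$, which is the precision needed for the fluctuations. The argument never compares two solutions of the SPDE, and no condition on $\beta$ arises.

\subsection{The Renormalization Flow}
We use the standard theory of uniformly parabolic equations, for which we refer to \cite{Lie}.

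\begin{lemma}\label{lem:flow}
For $F\in\FF$, the system \eqref{eq:flow} has a global smooth solution with $\Lambda\le\Phi_\tau',\sqrt{S_\tau}\le\Lambda^{-1}$. Its derivatives of order at least one are bounded on $[0,\beta]\times\R$ in terms of $\beta$, $\Lambda$ and bounds on the derivatives of $\bF_0$. If $\sigma=1$, then $S_\tau=1$, the function $\Phi_\tau'$ solves the logarithmic diffusion equation, and
\begin{equation}\label{eq:smoothing}
|\Phi_\tau^{(k+1)}|\le C(k,\Lambda)\,\tau^{-k/2},\qquad|\Phi_{\tau+s}-\Phi_\tau|\le C(\Lambda)\sqrt s.
\end{equation}
\end{lemma}

\begin{proof}
With $A=\Phi'$ and $\mathsf d=S/A$ we have $\partial_\tau A=(\mathsf dA')'$ and $\partial_\tau S=\mathsf dS''$. This system has scalar principal part and is locally solvable in H\"older spaces. The function $S'$ solves the same equation as $A$. By the maximum principle, $A$, $S$ and $S'$ stay within their initial bounds, so $\mathsf d$ is uniformly elliptic. The De Giorgi--Nash estimate for $A$ and the Krylov--Safonov estimate for $S$ bound a H\"older norm of $\mathsf d$. Schauder estimates then bound all derivatives, and the solution is global. Given $\mathsf d$, the equations for $\Phi$ and $F$ are linear. If $\sigma=1$, the interior versions of these estimates and scaling give the first bound in \eqref{eq:smoothing}. The second follows by integrating \eqref{eq:flow}.
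\end{proof}

Main Theorem \ref{thm1} will follow from the next statement by a change of variables.

\begin{proposition}\label{prop:general}
Let $v$ solve \eqref{eq:v}, with $\delta$ as in \eqref{eq:delta}. Define $\bar v$ and $\mathcal V$ by
\[
\partial_t\bar v=\Delta\Phi_\beta(\bar v),\quad\bar v(0)=v_0,\qquad\partial_t\mathcal V=\Delta\big(\Phi_\beta'(\bar v)\mathcal V\big)+\sqrt{S_\beta(\bar v)}\,\xi,\quad\mathcal V(0)=0.
\]
Then $\delta^{-1}\int_\Dom\varphi\,(F(v)-F_\beta(\bar v))\to\int_\Dom\varphi F_\beta'(\bar v)\mathcal V$ in law, jointly for finitely many $F\in\FF$ and $\varphi\in C^\infty(\overline\Dom)$.
\end{proposition}

\section{Scales and Exceptional Sets}

Fix $\kappa\in(0,\frac1{10}]$ and a solution $v$ of \eqref{eq:v}. We write $C$ and $\lesssim$ for constants which depend only on $\kappa,\beta,\Lambda,T,\eta$, on bounds for $v_0$ and $\bF_0(0)$, and on bounds for the derivatives of $v_0$ and $\bF_0$. We always take $\delta$ small in terms of these data. We extend $v$ to all times by $v(t)=v_0$ for $t<0$ and $v(t)=v(T)$ for $t>T$.

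For $\bx=(t,x)$ let $Q_r(\bx)=(t-r^2,t)\times B_r(x)$. We denote the mean of $f$ over this cylinder by $\sA_rf(\bx)$, and put $\osc_rf:=(\sA_rf^2-(\sA_rf)^2)^{1/2}$. The parabolic distance is $d(\bx,\by)$, and $\hk_\rho$ is the kernel of $P_\rho$.

\subsection{Mollification}
We use the parameters
\begin{equation}\label{eq:param}
L=\log^2\delta,\qquad\omega=e^{-L},\qquad p=\delta^{-3\kappa},\qquad\ell=e^{-p},\qquad\rho_0=\frac{\eps^2}{\omega^2},\qquad\rho_*=\ell^2.
\end{equation}
Note that $\omega$ is smaller than every power of $\delta$, and that $\log(\rho_*/\rho_0)\lesssim\delta^{-2}$. The flow will be run from $\rho_0$ to $\rho_*$, with
\begin{equation}\label{eq:tau}
\tau(\rho):=\frac{\delta^2}{16\pi}\log_+\frac\rho{\rho_0},\qquad\text{so that}\qquad0\le\beta-\tau(\rho_*)\lesssim\delta^2p.
\end{equation}

Relation \eqref{eq:formal2} requires some averaging in time. Let $\sT_\rho$ be convolution in time with the centered Gaussian of standard deviation $\omega\rho$, and let $\sP_\rho=\sT_\rho P_\rho$. The width $\omega\rho$ is short compared with $\rho$, but long compared with all scales below $\omega^2\rho$. For $r<\rho$ we have $\sP_\rho=\sP_{r,\rho}\sP_r$, where $\sP_{r,\rho}$ is again a Gaussian convolution. It is the propagator of
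\[
\cL:=\partial_\rho-D\cdot D,\qquad D:=(\nabla,\omega\sqrt\rho\,\partial_t).
\]
We have the rules
\begin{equation}\label{eq:rules}
\cL(fg)=f\cL g+g\cL f-2Df\cdot Dg,\qquad\cL\Psi(f)=\Psi'(f)\cL f-\Psi''(f)|Df|^2,
\end{equation}
and, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:grad}
|D\sP_{r,\rho}f|^2\lesssim(\rho-r)^{-1}\,\sP_{r,\rho}f^2.
\end{equation}

\subsection{Moderate and Negligible Fields}
There are $e^{C/\delta^2}$ microscopic cylinders, and the noise is not small on all of them. We therefore work outside of exceptional sets, which we measure by
\[
\mm:=\mathbb P\otimes e^{-\dist(t,[0,T])/\ell}\,dt\,dx\qquad\text{on }\Omega\times\R\times\T^2.
\]
An \emph{average} is a convolution with a probability measure $K$ such that $\int e^{|t|/\ell}\,dK\le10$. Averages have norm at most $10$ on $L^1(\mm)$. Examples are $\sT_\rho$ and $\sP_{r,\rho}$ for $\rho\le\rho_*$, and $\sA_r$ for $r^2\le\ell$.

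The following notions refer to families of random fields. The constants have to be uniform in $\eps$, in $q$, and in all scale parameters.
\begin{itemize}
\item For $q\in[e^{-p},1]$, an inequality holds \emph{$q$-mostly} if it fails on a set of $\mm$-measure at most $\delta^{-C}q$.
\item A field $f$ is \emph{moderate} if $\sup_t\|f(t)\|_{L^{kp}(\Omega\times\T^2)}\le\delta^{-C(k)}$ for every $k\ge1$.
\item A moderate field $f$ is \emph{negligible} if, for every $n$, the bound $|f|\le\delta^n$ holds $e^{-p}$-mostly.
\end{itemize}
Moderate fields are stable under sums, products, convolutions with kernels of bounded mass, and integration against measures of mass at most $\delta^{-C}$. By Chebyshev's inequality they are $e^{-p}$-mostly bounded by $\delta^{-C}$. Hence the product of a moderate and a negligible field is negligible. The constant $\sqrt\omega$ and the indicator $1_{t\notin[0,T]}$ are negligible. Negligible fields are $O(\delta^n)$ in $L^2(\mm)$ for every $n$.

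\begin{lemma}\label{lem:av}
Let $f_i$ be moderate with $|f_i|\le\theta_i$ $q$-mostly, uniformly in $i$. Let $K_i$ be averages, and let $\mu$ be a measure of mass at most $\delta^{-C}$. Then for every fixed $n$,
\[
\int K_i|f_i|\,\mu(di)\le\int\theta_i\,\mu(di)+\delta^n\qquad q\text{-mostly}.
\]
\end{lemma}

\begin{proof}
Since $q^{-1/p}\le e$, H\"older's inequality gives $\|f_i1_{|f_i|>\theta_i}\|_{L^1(\mm)}\le\delta^{-C}q^{1-1/p}\le e\delta^{-C}q$. Apply $K_i$, integrate in $i$, and use Markov's inequality.
\end{proof}

It matters that the loss is linear in $q$, because the number of times we use this lemma grows as $\delta\to0$.

\subsection{The Linear Equation}
Let $\zeta$ vanish for $t\le0$ and solve $d\zeta=\Delta\zeta\,dt+1_{[0,T]}\delta\sigma(v)\,dW_\eps$. Then
\begin{equation}\label{eq:pathwise}
\partial_t(v-\zeta)=\Delta\big(1_{[0,T]}\phi(v)-\zeta\big)\qquad\text{on }\R\times\T^2.
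\end{equation}
We use only that $\sigma(v)$ is adapted and bounded.

\begin{lemma}\label{lem:zeta}
For $n\ge2$, $d(\bx,\by)\le1$ and $0<\rho\le\rho_*$, with norms taken over $\Omega$,
\begin{equation}\label{eq:zeta1}
\begin{gathered}
\|\zeta(\bx)\|_{L^n}^2\lesssim n,\qquad\|\sP_\rho\zeta(\bx)\|_{L^2}^2\lesssim\delta^2\log\frac1\rho,\\
\|\zeta(\bx)-\zeta(\by)\|_{L^n}^2\lesssim n\delta^2\log\Big(1+\frac{d(\bx,\by)}\eps\Big).
\end{gathered}
\end{equation}
Moreover, for $r\le\frac14$ and $0\le\rho\le\rho_*$,
\begin{equation}\label{eq:zeta2}
(\osc_r\sP_\rho\zeta)^2\lesssim\delta^2\Big(p+\log_+\frac{r^2}{\rho+\eps^2}\Big)\qquad e^{-p}\text{-mostly}.
\end{equation}
\end{lemma}

\begin{proof}
For deterministic $k$, the integral $I(k)=\delta\int_\Dom k\sigma(v)\,dW_\eps$ has quadratic variation at most
\begin{equation}\label{eq:qv}
C\delta^2\int_0^T\min\big(\|k(s)\|_{L^2}^2,\ \eps^{-2}\|k(s)\|_{L^1}^2\big)\,ds.
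\end{equation}
It is therefore sub-Gaussian with this variance. For the heat kernel at a time lag $s\le T+2$, the integrand is $\lesssim(s+\eps^2)^{-1}$. For the difference of two heat kernels based at distance $r$, and $s\ge2r^2$, it is $\lesssim r^2s^{-1}(s+\eps^2)^{-1}$. Integrating in $s$ gives \eqref{eq:zeta1}.

In the same way, $\|(1-P_{\eps^2})\zeta(\bx)\|_{L^p}\lesssim\delta\sqrt p$. By the inequalities of Minkowski and Chebyshev, it therefore suffices to prove \eqref{eq:zeta2} for $\bar\zeta=P_{\eps^2}\sP_\rho\zeta$. Fix $\bx$, and let $\mathcal H$ be the space of mean-zero functions on $Q_r(\bx)$ with the normalized $L^2$ norm. We identify $\bar\zeta$ with its projection to $\mathcal H$. Then $\langle g,\bar\zeta\rangle=I(\mathcal Kg)$ for a deterministic operator $\mathcal K:\mathcal H\to L^2(\R\times\T^2)$, and so
\[
\E e^{\langle g,\bar\zeta\rangle}\le e^{\frac12\langle g,\Sigma g\rangle},\qquad\Sigma=C\delta^2\mathcal K^*\mathcal K.
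\]
The above computation for increments gives $\tr\Sigma\lesssim\delta^2(1+\log_+\frac{r^2}{\rho+\eps^2})$.

We also have $\|\Sigma\|\lesssim\delta^2$. Indeed, $\mathcal Kg$ is a mollification of the solution $k$ of the backward heat equation with source $g/|Q_r|$. If $\|g\|_{\mathcal H}=1$, then $\|k\|_{L^2(\T^2)}\lesssim1/r$ at time lags $s\le2r^2$. At larger lags $\|k\|_{L^2(\T^2)}\lesssim r/s$, because $g$ has mean zero.

As in \cite{HKZ}, we now replace $g$ by $\sqrt\lambda\,g$ and integrate over a standard Gaussian $g$, first in finite-dimensional subspaces. For $\lambda\|\Sigma\|\le\frac12$ this gives
\[
\E e^{\frac\lambda2\|\bar\zeta\|_{\mathcal H}^2}\le\det(1-\lambda\Sigma)^{-1/2}\le e^{\lambda\tr\Sigma}.
\]
Markov's inequality with $\lambda^{-1}=C\delta^2$ yields \eqref{eq:zeta2}.
\end{proof}

\subsection{Decay of Oscillation}
Let $\sa$ be measurable with values in $[\Lambda,\Lambda^{-1}]$. Suppose that $w\in L^2$ solves $\partial_tw=\Delta(\sa w+f)+h$ on $(t_0,t_1)\times\T^2$, where $t_1-t_0\le T+1$. Testing with $(1-\Delta)^{-1}w$ and using Gronwall's lemma gives
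\begin{equation}\label{eq:energy}
\|w\|_{L^2}\le C(\Lambda,T)\big(\|w(t_0)\|_{H^{-1}}+\|f\|_{L^2}+\|h\|_{L^2H^{-1}}\big).
\end{equation}

\begin{lemma}\label{lem:camp}
There is $\nu\in(0,\frac14)$, depending only on $\Lambda$, with the following property. Let $r\le\frac14$ and let $\Psi\in C^1(\R)$ satisfy $\Lambda\le\Psi'\le\Lambda^{-1}$. Suppose that $V,Z,e\in L^2(t-r^2,t;H^1(\T^2))$ satisfy
\[
\partial_t(V-Z)=\Delta(\Psi(V)+e-Z).
\]
Then at every point $\bx=(t,x)$,
\[
\osc_{\nu r}V\le\tfrac12\osc_rV+C\osc_rZ+C(\sA_re^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Subtracting a constant from $Z$, we may assume that $\sA_rZ(\bx)=0$. The function $w=V-Z$ solves $\partial_tw=\Delta(\Psi(w)+f)$ with $|f|\lesssim|Z|+|e|$. Let $\chi$ be a cut-off for $B_{r/2}(x)$ in $B_r(x)$. Let $\hat w\in L^2H^1$ solve $\partial_t\hat w=\Delta(\Psi(\hat w)+(1-\chi)f)$ on the torus, with $\hat w=w$ at time $t-r^2$. By \eqref{eq:energy}, $\|w-\hat w\|_{L^2}\lesssim\|f\|_{L^2(Q_r)}$.

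In $Q_{r/2}$ we have $\partial_t\hat w=\nabla\cdot(\Psi'(\hat w)\nabla\hat w)$. The De Giorgi--Nash theorem provides $C$ and $\gamma>0$, depending only on $\Lambda$, such that $\osc_{\nu r}\hat w\le C\nu^\gamma\osc_r\hat w$ for all $\nu\le\frac14$. Choose $\nu$ with $C\nu^\gamma\le\frac12$ and use the triangle inequality.
\end{proof}

\begin{lemma}\label{lem:crude}
The field $v$ is moderate. For $r\in[\rho_0,\rho_*]$, $s\ne0$ and $j\in\{0,1\}$, so is
\begin{equation}\label{eq:timereg}
(r/|s|)^{1/2}\,r^{j/2}\,\nabla^jP_r\big(v(\cdot+s)-v\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $t\in[0,T]$ and $r_i=\nu^i/4$. By \eqref{eq:pathwise}, Lemma \ref{lem:camp} applies with $V=v$, $Z=\zeta$ and $e=1_{(-\infty,0)}(\phi(v_0(x))-\phi(v_0))$. This $e$ is $O(r_i)$ on $Q_{r_i}(\bx)$. Summing over $i$ and using \eqref{eq:energy} for $v-\zeta$, we find at Lebesgue points
\[
|v|\lesssim(\sA_{1/4}v^2)^{1/2}+\sum_i\osc_{r_i}v\lesssim1+\|\zeta\|_{L^2(\Dom)}+\sum_i\osc_{r_i}\zeta.
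\]
By \eqref{eq:zeta1}, the right-hand side has $L^n(\Omega)$ norm $\lesssim\sqrt n\,\delta^{-2}$. Continuity in $L^2(\T^2)$ and Fatou's lemma extend the resulting bound in $L^n(\Omega\times\T^2)$ to every $t$.

For $|s|\ge r$ the claim on \eqref{eq:timereg} is now immediate. For $|s|\le r$, apply $r^{j/2}\nabla^jP_r$ to \eqref{eq:v}. The drift contributes $|s|/r$ times a moderate field, and the martingale has quadratic variation $\lesssim|s|/r$ by \eqref{eq:qv}.
\end{proof}

\section{Local Equilibrium}

With $\bF$ from Lemma \ref{lem:flow}, define
\[
X_\rho:=\sP_\rho v,\qquad\bY_\rho:=\sP_\rho\bF_0(v),\qquad\bE_\rho:=\bY_\rho-\bF_{\tau(\rho)}(X_\rho).
\]
We label components by the superscripts $\Phi,S,F$. These fields are moderate, as are $\sqrt\rho\,DX_\rho$ and $\sqrt\rho\,D\bY_\rho$. We have $\bE_0=0$, and \eqref{eq:pathwise} becomes
\begin{equation}\label{eq:coarse}
\partial_t(X_\rho-\sP_\rho\zeta)=\Delta\big(\Phi_{\tau(\rho)}(X_\rho)+e_\rho-\sP_\rho\zeta\big),\qquad e_\rho:=E^\Phi_\rho-\sP_\rho\big(1_{t\notin[0,T]}\phi(v)\big).
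\end{equation}
Here $e_\rho-E_\rho^\Phi$ is negligible. Both main theorems rest on the following estimate.

\begin{lel}
For all $\rho\in[\rho_0,\rho_*]$,
\[
\|\bE_\rho\|_{L^2(\Omega\times\Dom)}\lesssim\delta^{\frac32-3\kappa}.
\]
\end{lel}

The two implications described in Section \ref{sec:formal} are Lemmas \ref{lem:reg} and \ref{lem:stab} below. Throughout this section,
\[
\theta_0:=\delta\sqrt p\le\theta\le\delta^\kappa,\qquad e^{-p}\le q\le1,
\]
and all constants are independent of $\theta$ and $q$.

\subsection{Large-Scale Regularity}
We write $\Var_{r,\rho}f:=\sP_{r,\rho}f^2-(\sP_{r,\rho}f)^2$.

\begin{lemma}\label{lem:reg}
Let $\rho_1\ge0$ and $\max(2\rho_1,\rho_0/2)\le\rho\le\rho_*$ satisfy $\tau(\rho)-\tau(\rho_1)\le\theta^2$. If $|\bE_{\rho_1}|\le\theta$ $q$-mostly, then $\Var_{\rho_1,\rho}X_{\rho_1}\lesssim L^2\theta^2$ $q$-mostly, and
\begin{equation}\label{eq:reg}
|\bE_\rho|+\sqrt\rho\,\big(|DX_\rho|+|D\bY_\rho|\big)\lesssim L\theta\qquad q\text{-mostly}.
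\end{equation}
\end{lemma}

\begin{proof}
Write $V=X_{\rho_1}$, $\sP=\sP_{\rho_1,\rho}$, $\Var=\Var_{\rho_1,\rho}$ and $r_j=\nu^j\sqrt\ell$. Let $r_+$ and $r_-$ be the largest of the $r_j$ below $\sqrt\rho/\omega$ and $\omega\sqrt\rho$, respectively.

\step{1} We claim that $\osc_{r_j}V\lesssim\theta$ $q$-mostly if $r_-\le r_j\le r_+$. We may restrict to $t\le T$, since the other points have measure $\ell$. Iterating Lemma \ref{lem:camp} for \eqref{eq:coarse} gives
\[
\osc_{r_j}V\le2^{-j}\osc_{r_0}V+C\sum_{i<j}2^{i-j}\Big(\osc_{r_i}\sP_{\rho_1}\zeta+(\sA_{r_i}e_{\rho_1}^2)^{1/2}\Big).
\]
We have $p\lesssim j\lesssim\delta^{-2}$, so the first term is negligible. By Lemma \ref{lem:av}, $\sA_{r_i}e_{\rho_1}^2\lesssim\theta^2$ $q$-mostly. Moreover,
\[
\delta^2\log_+\frac{r_i^2}{\rho_1+\eps^2}\lesssim\tau(\rho)-\tau(\rho_1)+\delta^2(L+j-i).
\]
Hence \eqref{eq:zeta2} gives $\osc_{r_i}\sP_{\rho_1}\zeta\lesssim\theta\sqrt{j-i}$ $q$-mostly. Summing over $i$ proves the claim.

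\step{2} There are $O(L)$ scales between $r_-$ and $r_+$, so Step 1 gives $|\sA_{r_-}V-\sA_{r_+}V|\lesssim L\theta$ $q$-mostly. The kernel of $\sP$ has width of order $\sqrt\rho$ in space and $\omega\rho$ in time. Therefore the kernels of $\sP$ and $\sP\sA_{r_-}$ differ by $O(\omega)$ in $L^1$. Up to a negligible field, $\Var V$ thus equals
\[
\sP(\osc_{r_-}V)^2+\Var\sA_{r_-}V\le\sP(\osc_{r_-}V)^2+2\sP|\sA_{r_-}V-\sA_{r_+}V|^2+2\Var\sA_{r_+}V.
\]
A shift by $(s,y)$ changes the kernel of $\sA_{r_+}$ by $O(|s|/r_+^2+|y|/r_+)$ in $L^1$. So the last term is $\omega^2$ times a moderate field. Lemma \ref{lem:av} bounds the other two terms by $CL^2\theta^2$, $q$-mostly.

\step{3} Fix $\bx$ and let $m=X_\rho(\bx)$. Since $\bF_\tau$ is Lipschitz, we have at the point $\bx$
\[
\sP|V-m|^2+\sP|\bY_{\rho_1}-\bF_{\tau(\rho_1)}(m)|^2\lesssim\Var V+\sP|\bE_{\rho_1}|^2.
\]
The right-hand side is $q$-mostly $\lesssim L^2\theta^2$. Now \eqref{eq:reg} follows from Jensen's inequality, from \eqref{eq:grad}, and from $|\bF_{\tau(\rho)}-\bF_{\tau(\rho_1)}|\lesssim\theta^2$.
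\end{proof}

The lemma applies unconditionally with $\rho_1=0$, $\rho=\rho_0$ and $\theta=\theta_0$. With $z:=(\eta_\eps*\sigma(v))^2$, this gives
\begin{equation}\label{eq:init}
|\bE_{\rho_0}|+|\sP_{\rho_0/2}(z-\sigma^2(v))|\lesssim\Var_{0,\rho_0}v+\omega\lesssim L^2\theta_0^2\qquad e^{-p}\text{-mostly}.
\end{equation}
For $\bE_{\rho_0}$ the first inequality is Taylor's formula. For the second term, note that
\[
0\le\eta_\eps*\sigma^2(v)-z\lesssim\eta_\eps*(v-m)^2\qquad\text{for every constant }m.
\]
The kernel of $\sP_{\rho_0/2}(\eta_\eps*\cdot)$ is bounded by a multiple of the kernel of $\sP_{\rho_0}$, and it is $O(\omega)$-close in $L^1$ to the kernel of $\sP_{\rho_0/2}$. It remains to take $m=X_{\rho_0}(\bx)$.

\subsection{Correctors}
For $\rho\ge\rho_0$ let $\dot\tau=\delta^2/(16\pi\rho)$. The defect in \eqref{eq:formal2} is
\[
N_\rho:=DX_\rho\cdot DY_\rho^\Phi-\dot\tau\,Y_\rho^S.
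\]
For $g\in\{1,\cos,\sin\}$ we define the corrector
\begin{equation}\label{eq:J}
J_\rho^g:=\int_{\rho_0}^\rho\sP_{r,\rho}\big(g(X_r)N_r\big)\,dr,\qquad\text{so that}\qquad\cL J^g=g(X)N,\quad J^g_{\rho_0}=0.
\end{equation}
The field $rN_r$ is moderate. By \eqref{eq:grad}, so are $J_\rho^g$ and $\sqrt\rho\,DJ_\rho^g$. Although \eqref{eq:J} extends over up to $C\delta^{-2}$ dyadic scales, essentially only the last $O(L)$ of them contribute.

\begin{lemma}\label{lem:corr}
Let $\bar\rho\le\rho_*$, and suppose that \eqref{eq:reg} holds for all $\rho\in[\rho_0/2,\bar\rho]$. Then $|J_\rho^g|\lesssim L^3\theta^2$ $q$-mostly, for all $\rho\in[\rho_0,\bar\rho]$.
\end{lemma}

\begin{proof}
By \eqref{eq:reg}, $r|N_r|\lesssim L^2\theta^2$ $q$-mostly. Lemma \ref{lem:av} therefore gives the claimed bound for the part $r\ge\omega^2\rho$ of \eqref{eq:J}. From now on let $\rho_0\le r\le\omega^2\rho$. We write $f\simeq\tilde f$ if $r(f-\tilde f)$ is negligible. Such differences make a negligible contribution to \eqref{eq:J}.

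\step{1} We first remove the mollification in time. Let $\tilde X=P_rv$ and $\tilde Y=P_r\phi(v)$. Half the rate of quadratic variation of $\tilde X(\cdot,x)$ is
\[
\mathsf v(t,x)=\tfrac12\delta^2\,\big\|\eta_\eps*\big(\hk_r(x-\cdot)\sigma(v(t))\big)\big\|_{L^2}^2.
\]
Taking $\hk_r(x-\cdot)$ out of the convolution changes the function inside the norm by $O(\eps/r)$ in $L^2$, and $\eps\le\omega\sqrt r$. In the plane $\hk_r^2=(8\pi r)^{-1}\hk_{r/2}$, and periodization adds an error $O(e^{-1/(Cr)})$. Hence $\mathsf v\simeq\dot\tau P_{r/2}z$, with $\dot\tau$ evaluated at $r$.

By \eqref{eq:timereg}, $\omega r\partial_tX_r$ is $\sqrt\omega$ times a moderate field. Thus $DX_r\cdot DY_r^\Phi\simeq\nabla X_r\cdot\sT_r\nabla\tilde Y$. Again by \eqref{eq:timereg}, and up to $\simeq$, the factors $g(X_r)$ and $\nabla X_r$ can be moved inside $\sT_r$ and replaced there by $g(\tilde X)$ and $\nabla\tilde X$. We obtain
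\begin{equation}\label{eq:split}
\begin{gathered}
g(X_r)N_r\simeq\sT_r\tilde N+\dot\tau\,g(X_r)\big(\sT_rP_{r/2}z-Y_r^S\big),\\
\text{where}\quad\tilde N:=1_{[0,T]}\,g(\tilde X)\big(\nabla\tilde X\cdot\nabla\tilde Y-\mathsf v\big).
\end{gathered}
\end{equation}

\step{2} We claim that $\sP_{r,\rho}\sT_r\tilde N=P_{\rho-r}\sT_\rho\tilde N\simeq0$. Let $\hat g''=g$. It\^o's formula gives, on all of $\R\times\T^2$,
\[
\tilde N\,dt=-d\hat g(\tilde X)+1_{[0,T]}\nabla\cdot\big(\hat g'(\tilde X)\nabla\tilde Y\big)\,dt+1_{[0,T]}\,\delta\hat g'(\tilde X)\,P_r\big(\sigma(v)\,dW_\eps\big).
\]
Apply $rP_{\rho-r}\sT_\rho$. Moving the derivatives onto the kernel, the first two terms become moderate fields multiplied by $r/(\omega\rho)\le\omega$ and by $\sqrt{r/\rho}\le\omega$. In the third term, $\sT_\rho$ produces for each $(t,x)$ an It\^o integral with a deterministic weight, whose squared $L^2$ norm is $\lesssim(\omega\rho)^{-1}$. The integrator has rate of quadratic variation $\lesssim1/r$. By the Burkholder--Davis--Gundy and Minkowski inequalities, this term is a moderate field multiplied by $(r/(\omega\rho))^{1/2}\le\sqrt\omega$. This proves the claim.

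\step{3} It remains to treat the last term in \eqref{eq:split}. We have
\[
\sT_rP_{r/2}z-Y_r^S=\sT_rP_{r/2}\big(z-\sigma^2(v)\big)-\nabla\cdot\Xi,\qquad\Xi:=\int_{r/2}^r\sT_r\nabla P_s\sigma^2(v)\,ds.
\]
The first term on the right is an average of a field bounded in \eqref{eq:init}. The integrand of $\Xi$ is an average of $\nabla Y_s^S$, so $|\Xi|\lesssim\sqrt rL\theta$ $q$-mostly. Write
\[
g(X_r)\nabla\cdot\Xi=\nabla\cdot(g(X_r)\Xi)-g'(X_r)\nabla X_r\cdot\Xi.
\]
Under $\sP_{r,\rho}$, the divergence becomes $\sqrt{r/\rho}$ times a moderate field. The other term is $q$-mostly $\lesssim L^2\theta^2$. Since $\int\dot\tau\,dr\le\beta$, Lemma \ref{lem:av} bounds the total contribution to \eqref{eq:J} by $CL^2\theta^2$, $q$-mostly.
\end{proof}

\subsection{Stability of the Flow}

\begin{lemma}\label{lem:stab}
Under the hypothesis of Lemma \ref{lem:corr}, $|\bE_\rho|\le L^3\theta^{3/2}$ $q$-mostly, for all $\rho\in[\rho_0,\bar\rho]$.
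\end{lemma}

\begin{proof}
We drop the index $\rho$. Coefficient functions are evaluated at $(\tau(\rho),X)$, and a prime denotes the derivative in the second variable. Put
\[
\bg:=\frac{\bF''}{\Phi'},\qquad\bh:=g^\Phi\bg-2\bg',\qquad\bn:=(\cos,\sin),\qquad\Gamma:=\dot\tau+|DX|^2+|DE^\Phi|^2.
\]
The functions $\bg,\bh,\bn$ are bounded, together with their derivatives. So $D$ maps them to $O(\sqrt\Gamma)$, and $\cL$ maps them to $O(\Gamma)$. Since $DY^\Phi=\Phi'DX+DE^\Phi$, we have
\begin{equation}\label{eq:N}
N=\Phi'|DX|^2+DX\cdot DE^\Phi-\dot\tau Y^S.
\end{equation}
From $\cL X=0$, $\cL\bY=0$, \eqref{eq:rules} and \eqref{eq:flow} we obtain
\begin{equation}\label{eq:LE}
\cL\bE=\bg\,\big(\Phi'|DX|^2-\dot\tau S\big)=\bg\,\big(N+\dot\tau E^S-DX\cdot DE^\Phi\big).
\end{equation}
In particular $|N|+|\cL\bE|\lesssim\Gamma$.

\step{1} We remove $N$ from \eqref{eq:LE}. Define
\[
J:=J^1,\qquad\bK:=\tfrac12\big(\bn J-(J^{\cos},J^{\sin})\big),\qquad\bR:=\bE-\bg J-\bh\,(\bn'\cdot\bK).
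\]
Let $\vartheta=CL^3\theta^2$. Call a point \emph{good} at scale $\rho$ if $|J|,|\bK|\le\vartheta$ and $|\bE|\le\delta^{\kappa/2}$. For large $C$, Lemma \ref{lem:corr} and \eqref{eq:reg} show that points are $q$-mostly good at each scale. At good points, \eqref{eq:rules} and $|\bn'|=1$ give
\begin{align*}
\cL\bK&=-\bn'\,(DX\cdot DJ)+O(\vartheta\Gamma),\\
\cL(\bg J)&=\bg N-2\bg'\,(DX\cdot DJ)+O(\vartheta\Gamma),\\
\cL\big(\bh\,(\bn'\cdot\bK)\big)&=-\bh\,(DX\cdot DJ)+O\big(\vartheta\Gamma+\sqrt\Gamma\,|D\bK|\big),\\
DE^\Phi&=DR^\Phi+g^\Phi DJ+O\big(\vartheta\sqrt\Gamma+|D\bK|\big).
\end{align*}
Combine these with \eqref{eq:LE}. The terms containing $N$ cancel. By the choice of $\bh$, so do those containing $DX\cdot DJ$. Hence at good points
\begin{equation}\label{eq:LR}
|\cL\bR|\lesssim(|\bR|+\vartheta)\Gamma+\sqrt\Gamma\,\big(|D\bR|+|D\bK|\big).
\end{equation}

Now let $\bZ:=(\bR,\bK,\vartheta^{1/4}J,\vartheta^{3/4})$, so that $\vartheta\le\vartheta^{3/4}\le|\bZ|$. At good points,
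\[
|\bK||DJ|\le\vartheta^{3/4}|D\bZ|\le|\bZ||D\bZ|,\qquad\vartheta^{1/2}|J\cL J|\lesssim\vartheta^{3/2}\Gamma\le|\bZ|^2\Gamma.
\]
Together with \eqref{eq:LR} this gives $\bZ\cdot\cL\bZ\lesssim\Gamma|\bZ|^2+\sqrt\Gamma\,|\bZ||D\bZ|$. By \eqref{eq:rules} and Young's inequality,
\begin{equation}\label{eq:LZ}
\cL|\bZ|^2\le C_1\Gamma|\bZ|^2-|D\bZ|^2.
\end{equation}

\step{2} We introduce a weight which replaces $\Gamma$ by the integrable rate $\dot\tau$. Let $y:=J-\Lambda^{-1}(E^\Phi)^2$. By \eqref{eq:N} and Young's inequality, at good points
\begin{equation}\label{eq:Ly}
\cL y=N+\frac2\Lambda|DE^\Phi|^2-\frac2\Lambda E^\Phi\cL E^\Phi\ge\frac\Lambda4\Gamma-C\dot\tau.
\end{equation}
Set
\[
M:=\frac{16C_1}\Lambda,\qquad\Psi(y):=1-My+16M^2y^2,\qquad H:=\Psi(y)|\bZ|^2.
\]
We have $\Psi\ge\frac12$ everywhere. At good points $y$ is small, so $\Psi\le2$ and $-2M\le\Psi'\le-M/2$. By \eqref{eq:rules},
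\[
\cL H=\Psi\,\cL|\bZ|^2+|\bZ|^2\Psi'\cL y-32M^2|\bZ|^2|Dy|^2-2\Psi'Dy\cdot D|\bZ|^2.
\]
At good points the last term is at most $8M|\bZ||Dy||D\bZ|\le32M^2|\bZ|^2|Dy|^2+\frac12|D\bZ|^2$. Inserting \eqref{eq:LZ} and \eqref{eq:Ly}, we find there
\[
\cL H\le\Big(2C_1-\frac{M\Lambda}8\Big)\Gamma|\bZ|^2+C\dot\tau|\bZ|^2\le C\dot\tau H.
\]

\step{3} The fields $H$ and $\rho\cL H$ are moderate. Indeed, they are bounded by polynomials in $|\bE|$, $|J^g|$, $\sqrt\rho|DX|$, $\sqrt\rho|D\bY|$ and $\sqrt\rho|DJ^g|$. Almost surely all these fields are bounded on $[\rho_0,\bar\rho]\times\R\times\T^2$, and $H$ is smooth. Duhamel's formula for $e^{-C\tau}H$ and $\tau\le\beta$ give
\[
H_\rho\lesssim\sP_{\rho_0,\rho}H_{\rho_0}+\int_{\rho_0}^\rho\sP_{r,\rho}\big(1_{\text{not good}}\;r|\cL H_r|\big)\,\frac{dr}r.
\]
The correctors vanish at $\rho_0$, so $H_{\rho_0}\lesssim\vartheta^{3/2}$ $q$-mostly by \eqref{eq:init}. The field in parentheses is $q$-mostly zero. By Lemma \ref{lem:av}, $H_\rho\lesssim\vartheta^{3/2}$ $q$-mostly. Therefore, $q$-mostly,
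\[
|\bE_\rho|\lesssim|\bR|+\vartheta\lesssim\vartheta^{3/4}\lesssim L^{9/4}\theta^{3/2}.
\]
For small $\delta$ the implicit constant is at most $L^{3/4}$.
\end{proof}

\subsection{Proof of the Local Equilibrium Lemma}
Let $\mathrm H(\bar\rho,\theta,q)$ be the statement that $\mm(|\bE_\rho|>\theta)\le q$ for all $\rho\in[\rho_0,\bar\rho]$. We claim that
\begin{equation}\label{eq:ind}
\mathrm H(\bar\rho,\theta,q)\ \Longrightarrow\ \mathrm H(\bar\rho',L^3\theta^{3/2},q/\omega)
\end{equation}
whenever $\rho_0\le\bar\rho\le\bar\rho'\le\rho_*$ and $\tau(\bar\rho')\le\tau(\bar\rho)+\theta^2$. Indeed, let $\rho\in[\rho_0/2,\bar\rho']$. Apply Lemma \ref{lem:reg} with $\rho_1=0$ if $\rho<2\rho_0$, and with $\rho_1=\min(\rho/2,\bar\rho)$ otherwise. This gives the hypothesis of Lemma \ref{lem:stab} up to $\bar\rho'$. The exceptional set in its conclusion has measure at most $\delta^{-C}q$, with $C$ independent of $\bar\rho$, $\theta$ and $q$. Since $\delta^{-C}\le1/\omega$, \eqref{eq:ind} follows.

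By \eqref{eq:init}, $\mathrm H(\rho_0,\delta^\kappa,e^{-p}/\omega)$ holds. Note that $L^3\theta^{3/2}\le\theta^{5/4}$ for $\theta\le\delta^\kappa$. We first apply \eqref{eq:ind} repeatedly with $\theta=\delta^\kappa$, and reach $\bar\rho=\rho_*$ in at most $\beta\delta^{-2\kappa}+1$ steps. Keeping $\bar\rho=\rho_*$, a bounded number of further steps lowers $\theta$ to $\theta_0$, and we then apply \eqref{eq:ind} once more. Throughout,
\[
q\le\exp(-p+CL\delta^{-2\kappa})\le e^{-p/2}.
\]
Thus $\mathrm H(\rho_*,L^3\theta_0^{3/2},e^{-p/2})$ holds. Since $\bE_\rho$ is moderate and $L^3\theta_0^{3/2}\le\delta^{3/2-3\kappa}$, H\"older's inequality completes the proof. \qed

\section{Fluctuations and Proof of the Main Theorems}

In this section $\kappa=\frac1{10}$, so the error in the Local Equilibrium Lemma is $\delta^{6/5}$. Unless indicated otherwise, $\|\cdot\|$ is the norm of $L^2(\Omega\times\Dom)$.

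\subsection{Application of Local Equilibrium}

\begin{proof}[Proof of Proposition \ref{prop:general}]
Write $\sP=\sP_{\rho_*}$ and $X=\sP v$. By the Local Equilibrium Lemma and \eqref{eq:tau},
\begin{equation}\label{eq:final}
\|\sP\bF_0(v)-\bF_\beta(X)\|\lesssim\delta^{6/5}.
\end{equation}

\step{1} By \eqref{eq:coarse}, the function $w=X-\sP\zeta-\bar v$ solves $\partial_tw=\Delta(\sa w+f)$. Here $\sa$ is a difference quotient of $\Phi_\beta$, and $\|f\|\lesssim\|\sP\zeta\|+\delta^{6/5}$. By \eqref{eq:zeta1} and \eqref{eq:timereg}, both $\|f\|$ and $\|w(0)\|_{L^2(\Omega\times\T^2)}$ are $\lesssim\delta\sqrt p$. So \eqref{eq:energy} gives
\begin{equation}\label{eq:lln}
\|X-\bar v\|^2\lesssim\delta^2p\le\delta^{6/5}.
\end{equation}

\step{2} If a moderate field is integrated over $\Dom$ against a smooth function, then applying $\sP$ to the field changes the integral by at most $\delta^{-C}\sqrt{\rho_*}$ in $L^1(\Omega)$. Hence \eqref{eq:final}, Taylor's formula and \eqref{eq:lln} yield, for smooth $\chi$,
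\begin{equation}\label{eq:BG}
\E\Big|\int_\Dom\chi\,\big(\bF_0(v)-\bF_\beta(\bar v)-\bF_\beta'(\bar v)(v-\bar v)\big)\Big|\le C(\chi)\,\delta^{6/5}.
\end{equation}
In the language of particle systems, this is a Boltzmann--Gibbs principle.

\step{3} We conclude with the martingale central limit theorem, as in \cite{DG2}. Let $\psi$ be the smooth solution of $-\partial_t\psi=\Phi_\beta'(\bar v)\Delta\psi+\varphi F_\beta'(\bar v)$ with $\psi(T)=0$. Testing the equation for $v-\bar v$ with $\psi$ gives
\[
\int_\Dom\varphi F_\beta'(\bar v)(v-\bar v)=\int_\Dom\Delta\psi\,\big(\phi(v)-\Phi_\beta(\bar v)-\Phi_\beta'(\bar v)(v-\bar v)\big)+\delta\int_\Dom\psi\sigma(v)\,dW_\eps.
\]
Using \eqref{eq:BG} on both sides, we obtain
\[
\frac1\delta\int_\Dom\varphi\,\big(F(v)-F_\beta(\bar v)\big)=\int_\Dom\psi\sigma(v)\,dW_\eps+O(\delta^{1/5})\qquad\text{in }L^1(\Omega).
\]
The stochastic integral $I$ on the right has quadratic variation $\langle I\rangle=\int_\Dom\psi^2z+O(\eps)$, which is bounded. By \eqref{eq:init}, \eqref{eq:final} and \eqref{eq:lln}, it converges in probability to $\int_\Dom\psi^2S_\beta(\bar v)$. This is the variance of $\int_\Dom\varphi F_\beta'(\bar v)\mathcal V$. Since $\E\exp(i\lambda I+\frac{\lambda^2}2\langle I\rangle)=1$ for all real $\lambda$, convergence in law follows. Applying this argument to linear combinations of the functions $\psi$ gives joint convergence.
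\end{proof}

\subsection{Proof of Main Theorem \ref{thm1}}
Recall that $v=b(u_\eps)$ solves \eqref{eq:v} with $\phi=b^{-1}$ and $\sigma=c_0\circ\phi$. The equations \eqref{eq:pme} are uniformly parabolic and have global smooth solutions, as in Lemma \ref{lem:flow}. For any solution $G_\tau$ of the second equation, define $F_\tau$ by $G_\tau=F_\tau\circ b_\tau$. Since $b_\tau$ solves the same equation and $b_\tau'=c_\tau$, the chain rule gives
\[
\partial_\tau F_\tau=(c_\tau^3\circ b_\tau^{-1})\,F_\tau''.
\]
The function $G_\tau(u)=u$ is such a solution. So is $G_\tau=c_\tau^2$, by the porous medium equation. They give $\Phi_\tau=b_\tau^{-1}$ and $S_\tau=c_\tau^2\circ\Phi_\tau$, for which $S_\tau/\Phi_\tau'=c_\tau^3\circ\Phi_\tau$. Hence $(\Phi_\tau,S_\tau,G_\tau\circ\Phi_\tau)$ solves \eqref{eq:flow}, with the bounds stated in Lemma \ref{lem:flow}.

We apply Proposition \ref{prop:general}. The function $\bar u=\Phi_\beta(\bar v)$ solves \eqref{eq:ubar}, and $\Phi_\beta'(\bar v)=S_\beta(\bar v)^{-1/2}=\bar a(\bar u)$. Therefore $U=\bar a(\bar u)\mathcal V$ satisfies
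\[
\partial_tU=\bar a'(\bar u)\,\partial_t\bar u\,\mathcal V+\bar a(\bar u)\Delta U+\xi,
\]
which is \eqref{eq:U}. Finally, $F_0(v)=G(u_\eps)$, $F_\beta(\bar v)=G_\beta(\bar u)$ and $F_\beta'(\bar v)\mathcal V=G_\beta'(\bar u)U$. \qed

\subsection{Linear Response}
From now on $u=u_\eps$ solves \eqref{eq:div}. We write $\sa=a(u)$ and $\bar a=\bar a_\eps$, and define $\delta$ by \eqref{eq:delta} with $\beta=1$. Then $v=\delta u$ solves \eqref{eq:v} with $\sigma=1$ and $\phi(m)=\int_0^ma(s/\delta)\,ds$. By scaling,
\[
\Phi_\tau'(m)=A_{\tau/\delta^2}(m/\delta),\qquad\text{so that}\qquad\bar a=\Phi_1'(0).
\]
The higher derivatives of $\phi$ are not bounded uniformly in $\eps$. For this reason we will obtain local equilibrium only with an error $o(1)$, rather than $o(\delta)$. We gain the missing factor $\delta$ by an integration by parts of Bismut--Elworthy--Li type \cite{EL}, spread over many scales by a logarithmic cut-off as in the Mermin--Wagner argument. All constants and $o(1)$ terms below are uniform in $a$, and in $u_0$ from a bounded subset of $L^2$.

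Let $\cS g$ be the solution of $\partial_tw=\Delta(\sa w)+g$ with $w(0)=0$. For fixed $\eps$ the coefficient $\sa$ is almost surely H\"older continuous. For each realization, the fundamental solution is the transition kernel of the diffusion with generator $\sa\Delta$. It is therefore a probability kernel, and its mean square displacement in time $s$ is at most $4s/\Lambda$.

By \eqref{eq:energy}, $u\in L^2(\Dom)$ is a Lipschitz function of the initial value and of shifts of $\xi$ by $g\in L^2(\Dom)$. Applying \eqref{eq:energy} to difference quotients shows that the derivatives solve the linearized equation. In particular, the derivative in the direction $g$ is $\cS(\eta_\eps*g)$. Consequently the functionals $\mathcal G$ of $u$ used below are Malliavin differentiable. For adapted $g$ with $\|g\|<\infty$, the duality formula \cite[Section 1.3]{Nua} reads
\begin{equation}\label{eq:ibp}
\E\Big[\mathcal G(u)\int_\Dom g\,dW\Big]=\E\big[\mathcal G'(u).\cS(\eta_\eps*g)\big].
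\end{equation}

\begin{lemma}\label{lem:response}
Let $w$ solve $\partial_tw=\Delta(\sa w)+h$ with $w(0)=w_0$, where $h$ is adapted and $w_0$ is deterministic. Then, uniformly for $\chi$ in bounded subsets of $C^1(\overline\Dom)$,
\[
\Big|\E\int_\Dom\chi\,(\sa-\bar a)w\Big|\le o(1)\,\big(\|h\|+\|w_0\|_{L^2}\big)\qquad\text{as }\eps\to0.
\]
\end{lemma}

\begin{proof}
We normalize $\|h\|+\|w_0\|_{L^2}=1$, so that $\|w\|\lesssim1$ by \eqref{eq:energy}. Fix $\lambda\in(0,\frac14)$, and let $\rho=\eps^{2\lambda}$ and $\tau=\tau(\rho)=1-\lambda+o(1)$. Let $K$ be the kernel of $\sP_\rho$, restricted to $\{|t|\le\rho^{1/2},|x|\le\rho^{1/4}\}$ and normalized. It differs from that kernel by $O(\rho^{1/2})$ in $L^1$. On $\Dom':=(\rho^{1/4},T-\rho^{1/4})\times\T^2$ define
\[
f:=K*\phi(v)-\Phi_\tau(K*v).
\]

\step{1} We claim that
\begin{equation}\label{eq:rough}
\|f\|_{L^2(\Omega\times\Dom')}=o(1),\qquad\|\Phi_\tau'(K*v)-\bar a\|_{L^2(\Omega\times\Dom')}\lesssim\sqrt\lambda+o(1).
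\end{equation}
Fix $s\in(0,1)$. Let $\tilde v$ solve \eqref{eq:v} with $\Phi_s$ in place of $\phi$, with $\sigma=1$, and with $\tilde v(0)=0$. By \eqref{eq:smoothing} these data are bounded uniformly in $\eps$ and $a$. The Local Equilibrium Lemma therefore gives
\[
\|\sP_\rho\Phi_s(\tilde v)-\Phi_{s+\tau}(\sP_\rho\tilde v)\|=o(1).
\]
We compare $\sP_\rho\tilde v$ with the constant solution $0$, as in the proof of \eqref{eq:lln}. Since $\delta^2\log(1/\rho)=16\pi\lambda$, this gives $\|\sP_\rho\tilde v\|\le C\sqrt\lambda+o(1)$, with $C$ independent of $s$. As $\tilde v$ is moderate, we may replace $\sP_\rho$ by convolution with $K$ in both bounds.

The noise cancels in $v-\tilde v$, so \eqref{eq:energy} and \eqref{eq:smoothing} give $\|v-\tilde v\|\lesssim\sqrt s+\delta$. Hence, in $L^2(\Omega\times\Dom')$, the norm of $f$ is $\lesssim\sqrt s+o(1)$, and that of $K*v$ is $\lesssim\sqrt\lambda+\sqrt s+o(1)$. By \eqref{eq:smoothing} and \eqref{eq:flow}, $|\Phi_\tau'(m)-\Phi_1'(0)|\lesssim|m|+|1-\tau|$. Letting $s\to0$ after $\eps\to0$ proves \eqref{eq:rough}.

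\step{2} For $\bx\in\Dom'$ define the random linear form
\[
l_\bx(\tilde w):=\big(K*(\sa\tilde w)-\Phi_\tau'(K*v)\,K*\tilde w\big)(\bx),\qquad\text{so that}\quad|l_\bx(\tilde w)|\lesssim(K*|\tilde w|)(\bx).
\]
Note that $\delta\,l_\bx$ is the derivative of $f(\bx)$ with respect to $u$. Since $K*(1_{\Dom'}\chi)\to\chi$ in $L^2(\Dom)$, \eqref{eq:rough} gives
\begin{equation}\label{eq:reduce}
\Big|\E\int_\Dom\chi\,(\sa-\bar a)w\Big|\lesssim\int_{\Dom'}|\E\,l_\bx(w)|\,d\bx+\sqrt\lambda+o(1).
\end{equation}

Let $\gamma(s)$ equal $1$ for $s\le\rho^{1/2}$ and $0$ for $s\ge\rho^{1/4}$, and be affine in $\log s$ in between. Then
\begin{equation}\label{eq:cutoff}
\int|\gamma'(s)|\,ds=1,\qquad\int s\,\gamma'(s)^2\,ds=\frac4{\log(1/\rho)}\le\frac{\delta^2}\lambda.
\end{equation}
Fix $\bx=(t,x)\in\Dom'$. The function $(t',x')\mapsto\gamma(t-t')w(t',x')$ vanishes at $t'=0$ and agrees with $w$ on the support of $K(\bx-\cdot)$. Thus, for a parameter $M\ge2$,
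\[
l_\bx(w)=l_\bx(\cS g_\bx^1)+l_\bx(\cS g_\bx^2)+l_\bx(\cS g_\bx^3),
\]
where
\begin{gather*}
g_\bx^1=\gamma(t-t')\,h,\qquad g_\bx^2=|\gamma'(t-t')|\,w\,1_{|x'-x|>M\sqrt{t-t'}},\\
g_\bx^3=|\gamma'(t-t')|\,w\,1_{|x'-x|\le M\sqrt{t-t'}}.
\end{gather*}

\step{3} We estimate the three terms. The source $g_\bx^1$ does not depend on $x$, and only its values for $|t'-t|\le\rho^{1/4}$ matter. Since the fundamental solution contracts $L^1(\T^2)$,
\[
\int_{\Dom'}\E|l_\bx(\cS g_\bx^1)|\,d\bx\lesssim\rho^{1/4}.
\]

Mass emitted by $g_\bx^2$ at $(t',x')$ reaches the support of $K(\bx-\cdot)$ only if it travels a distance of at least $(M-1)\sqrt{t-t'}$ in a time of at most $2(t-t')$. By Chebyshev's inequality, the fundamental solution gives such displacements a weight $\lesssim M^{-2}$. Integrating $K$ over $x$ and then using \eqref{eq:cutoff}, we obtain
\[
\int_{\Dom'}\E|l_\bx(\cS g_\bx^2)|\,d\bx\lesssim M^{-2}\,\E\|w\|_{L^1(\Dom)}\lesssim M^{-2}.
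\]

The source $g_\bx^3$ is adapted, and \eqref{eq:cutoff} gives $\int_{\Dom'}\|g_\bx^3\|^2\,d\bx\lesssim M^2\delta^2/\lambda$. By \eqref{eq:ibp} and It\^o's isometry,
\[
\big|\E\,l_\bx\big(\cS(\eta_\eps*g_\bx^3)\big)\big|=\frac1\delta\Big|\E\Big[f(\bx)\int_\Dom g_\bx^3\,dW\Big]\Big|\le\frac1\delta\,\|f(\bx)\|_{L^2(\Omega)}\,\|g_\bx^3\|.
\]
Moreover, $\|g-\eta_\eps*g\|_{H^{-1}}\lesssim\eps\|g\|_{L^2}$ and $\|K\|_{L^2}\lesssim\omega^{-1/2}\rho^{-1}$. So \eqref{eq:energy} gives
\[
\E\big|l_\bx\big(\cS(g_\bx^3-\eta_\eps*g_\bx^3)\big)\big|\lesssim\omega^{-1/2}\eps^{1-2\lambda}\,\|g_\bx^3\|.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:rough}, $\int_{\Dom'}|\E\,l_\bx(\cS g_\bx^3)|\,d\bx\le M\lambda^{-1/2}o(1)$.

The upper limit of \eqref{eq:reduce} as $\eps\to0$ is therefore $\lesssim M^{-2}+\sqrt\lambda$, uniformly in $h$ and $w_0$. Let $M\to\infty$ and $\lambda\to0$.
\end{proof}

\subsection{Proof of Main Theorem \ref{thm2}}
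Let $\psi$ solve $-\partial_t\psi=\bar a\Delta\psi+\varphi$ with $\psi(T)=0$. Its derivatives are bounded uniformly in $\bar a\in[\Lambda,\Lambda^{-1}]$. Testing the equation for $u-U_\eps$ with $\psi$ gives
\[
\int_\Dom\varphi\,(u-U_\eps)=\mathcal G+\int_\Dom(\eta_\eps*\psi-\psi)\,dW,\qquad\mathcal G:=\int_\Dom\Delta\psi\int_0^u(a(s)-\bar a)\,ds.
\]
The stochastic integral is $O(\eps)$ in $L^2(\Omega)$. It remains to bound the variance and the mean of $\mathcal G$.

By the martingale representation theorem, $\mathcal G-\E\mathcal G=\int_\Dom g\,dW$ for an adapted $g$, and $\|g\|^2$ is the variance of $\mathcal G$. By \eqref{eq:ibp} and Lemma \ref{lem:response},
\[
\|g\|^2=\E\int_\Dom\Delta\psi\,(\sa-\bar a)\,\cS(\eta_\eps*g)\le o(1)\,\|g\|.
\]
Hence the variance tends to zero.

For the mean, replace $u_0$ by $su_0$ with $s\in[0,1]$. For $s=0$ the law of $u$ is invariant under spatial translations. Since $\Delta\psi$ has spatial mean zero, $\E\mathcal G=0$ in this case. The derivative of $\E\mathcal G$ in $s$ is $\E\int_\Dom\Delta\psi\,(\sa-\bar a)w$, where $\partial_tw=\Delta(\sa w)$ and $w(0)=u_0$. By Lemma \ref{lem:response} this is $o(1)$, uniformly in $s$. Hence $\E\mathcal G\to0$ for $s=1$ as well. \qed

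\end{document}
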